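\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{examp}{Example}
\newtheorem{prob}{Open Problem}
\newenvironment{proof}{\par\noindent Proof:\ \ }{\QED}
\newenvironment{example}{\begin{examp}\rm}{\end{examp}}
\newenvironment{problem}{\begin{prob}\rm}{\end{prob}}
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\D}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\MM}{\mathbb M}
\newcommand{\hh}{\hat h}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\size}{\operatorname{size}}
\begin{document}
\title{Additive Polynomials and Unlikely Intersections on Curves in Products of Drinfeld Modules}
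\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove the Zilber--Pink statement for curves in products of Drinfeld
modules of generic characteristic: if no linear relation holds on the whole
curve, then only finitely many of its points satisfy two independent
relations. The ranks, the endomorphism rings, the number of factors and the
ground field are arbitrary. We also allow the relations to take values in
modules of finite rank. The proof treats the functions on the curve as a
free module over the ring of additive polynomials, and limits of relations
as Laurent series in the inverse of the Frobenius.
\end{abstract}

\section{Introduction}
In [Ku], F.-V.~Kuhlmann studies fields of characteristic $p$ as modules over
rings of additive polynomials. He shows that a function field in one
variable, taken modulo its perfect constant field, is a free module. Every
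function thus has a normal form with respect to a Frobenius-closed basis,
and its poles can be read off from this form. The present paper applies this
idea to a diophantine problem which is not considered in [Ku].

A curve in a product of Drinfeld modules has infinitely many points that
satisfy one linear relation. The Zilber--Pink principle predicts that two
independent relations occur only finitely often, unless some relation holds
on the whole curve. I will prove this for modules of arbitrary rank, with or
without complex multiplication, and for products of different modules.

The next section states the theorems, compares them with earlier work and
explains where additive polynomials enter. The module theory is developed in
Section~\ref{sectmod}, and Section~\ref{sectlim} introduces heights and
limits of relations. The last three sections contain the main proofs. For
background on Drinfeld modules, see [Go].

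\section{The role of additive polynomials in unlikely intersections}
Let $\Omega$ be an algebraically closed field of characteristic $p>0$. We
write $\varphi$ for the Frobenius and $\Omega[\varphi]$ for the ring of
additive polynomials, in which $\varphi c=c^p\varphi$. This ring is left and
right euclidean ([Ku], Theorem~2). Its skew field of fractions
$\Omega(\varphi)$ lies both in $\Omega((\varphi))$ and in
\[\D\;:=\;\Omega((\varphi^{-1}))\,.\]
For $\theta\in\D$ we set $\|\theta\|=p^{\deg\theta}$. For a vector we take
the maximum over its entries.

Fix $t\in\Omega$ transcendental over $\Fp$. A {\bf Drinfeld module} is an
additive polynomial
\[\psi\;=\;t+b_1\varphi+\ldots+b_r\varphi^r\,,\qquad r\geq1,\ b_r\ne0\,.\]
Its centralizer $R$ in $\Omega[\varphi]$ is its {\bf endomorphism ring}. We
use the following facts ([Go], Section~4.7). The ring $R$ is a commutative
domain, free of finite rank over $\Fp[\psi]$, and it does not grow when
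$\Omega$ is enlarged. The constant term map $\iota:R\to\Omega$ is injective.
The ring $R\otimes\Fp((1/\psi))$ is a field. We write $E\subset
\Omega(\varphi)$ for the fraction field of $R$, and $E_\infty$ for its closure in
$\D$. Then $E_\infty$ is a local field, and all its elements lie within a
fixed distance $c_0$ of $R$. A Drinfeld $A$-module of generic characteristic
in the usual sense yields such a $\psi$, with the same endomorphism ring,
once we choose a non-constant $t\in A$.

We call $\psi_1$ and $\psi_2$ {\bf commensurable} if $fE_1f^{-1}=E_2$ for
some $f\in\Omega(\varphi)^\times$. By the Nullstellensatz, this does not
depend on $\Omega$. Isogenous modules are commensurable. The converse holds
if $E_1$ and $E_2$ are separable over $\Fp(t)$. Indeed, conjugation by $f$
raises constant terms to a power $p^j$ with $j\in\mathbb Z$, separability
forces $j=0$, and then $f\psi_1f^{-1}=\psi_2$. In general, commensurability
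is the notion we need:

\begin{example}
Take $\psi_1=(t^{1/p}+\varphi)^p$ and $\psi_2=t+\varphi$. These modules have
different ranks, so they are not isogenous. But
$\varphi\psi_1=\psi_2^p\varphi$, and so the curve $x_2=x_1^p$ contains
infinitely many torsion points of $\psi_1\times\psi_2$. That the Frobenius
causes trouble for factors of different ranks is also pointed out in [BNS1].
\end{example}

After applying suitable non-zero additive polynomials to its coordinates,
every product of Drinfeld modules takes the form
\begin{equation}\label{G}
G\;=\;\psi_1^{\times n_1}\times\ldots\times\psi_q^{\times n_q}\,,\qquad
\psi_1,\ldots,\psi_q\mbox{ pairwise incommensurable.}
\end{equation}
Its $n=n_1+\ldots+n_q$ coordinates fall into $q$ {\bf blocks}. A {\bf
relation} on the $j$-th block is a non-zero vector $a\in R_j^{n_j}$, filled
up with zeros to length $n$. We view it as the function
$a(x)=\sum_la_l(x_l)$. Two relations are {\bf independent} if they belong to
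different blocks, or are $R_j$-linearly independent on the same block $j$.

\begin{theorem}\label{ZP}
Let $C$ be an irreducible curve in $G$ on which no relation vanishes
identically. Then there are only finitely many $x\in C(\Omega)$ for which
there are independent relations $a,b$ with $a(x)=b(x)=0$.
\end{theorem}

We will deduce this from the following version.

\begin{theorem}\label{ZPG}
Let $C$ be an irreducible curve in $G$ on which no relation is constant. For
each $j$, let $\Gamma_j\subset\Omega$ be an $R_j$-module of finite rank.
Then there are only finitely many $x\in C(\Omega)$ at which two independent
relations take values in the modules $\Gamma_j$ of their blocks.
\end{theorem}

For curves in tori over number fields, the corresponding theorem is due to
Maurin [Ma], after Bombieri, Masser and Zannier [BMZ]. For curves in abelian
varieties over number fields it is due to Habegger and Pila [HP]. The
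preprint [OAI] treats abelian varieties over $\overline{\mathbb Q}$ in all
dimensions. None of these results is used here.

For Drinfeld modules, the closest work I know is that of Brownawell and
Masser [BM]. They conjecture Theorem~\ref{ZP} for powers of the Carlitz
module $t+\varphi$, which has rank $1$, and prove it for $n=3$ by means of a
lower bound for heights of Dobrowolski type. In higher rank, earlier work
concerns the Manin--Mumford and Mordell--Lang conjectures of Denis [De1].
Scanlon [Sc] proved the former for powers of one module. Binyamini, Novikov
and Saettone [BNS1] treat products of two modules of equal rank, and in
[BNS2] they name higher unlikely intersections in products of Drinfeld
modules as a further goal. Cases of the Mordell--Lang conjecture were proved
by Ghioca [Gh] and by Ghioca and Tucker [GT]. In all these statements the
points lie in a module of finite rank, whereas in Theorems~\ref{ZP}
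and~\ref{ZPG} they do not.

\subsection{Role \#1: limits of relations}
Infinitely many pairs of relations, suitably scaled, accumulate at two
vectors with entries in fields $E_{j,\infty}$. Passing to such limits is
familiar from the work of Habegger [Ha] and of DeMarco and Mavraki [DM]. In
characteristic $p$ the limits lie in $\D$, and so they act on the free
module of [Ku]. This lets us compute their pole orders by linear algebra.
With the height of Section~\ref{sectlim}, Theorem~\ref{ZPG} then splits into
the next two theorems.

\subsection{Role \#2: points of large height}
\begin{theorem}\label{large}
The points considered in Theorem~\ref{ZPG} have bounded height.
\end{theorem}
We expand a point in a Taylor series, which gives a second point on a
deformed curve. A series $g\in\D$ intertwines the Drinfeld module with its
deformation, and on a finitely generated module, Taylor expansion is
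asymptotically multiplication by $g$. This yields two conditions on a
surface, which turn out to be too many. Comparing two points on a product of
curves goes back to Mumford and is used for tori in [BHMZ]. Differentiating
points over function fields goes back to Manin (cf.\ [Vo]). Our main
external input is Zywina's theorem [Zy] on the Galois representation of Yu
[Yu].

\subsection{Role \#3: points of bounded height}
\begin{theorem}\label{small}
Only finitely many of the points considered in Theorem~\ref{ZPG} have height
below a given bound.
\end{theorem}
Here we need neither a bound of Lehmer type nor a counting theorem. Instead,
we compute a commutator of two power series at a pole of $t$, and then apply
Siu's inequality, as is done in [Ha].

\subsection{What remains open}
Our proofs are restricted to curves, and they use compactness.
\begin{problem}
Does Theorem~\ref{ZP} extend to subvarieties of higher dimension, for
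modules of arbitrary rank? Can it be made effective?
\end{problem}

\section{Curves and modules over rings of additive polynomials}\label{sectmod}
\begin{lemma}\label{cent}
If $e\in R$ has positive degree, then its centralizer in $\Omega(\varphi)$
is $E$.
\end{lemma}
\begin{proof}
Note that $\iota(e)$ is transcendental, so $e$ is itself a Drinfeld module.
Its endomorphism ring is commutative and contains $\psi$, hence equals $R$.
Let $\alpha\ne0$ commute with $e$. The left ideal $I=\{P\in\Omega[\varphi]
\mid P\alpha\in\Omega[\varphi]\}$ is non-zero and satisfies $Ie\subseteq I$.
Let $P$ generate it. Then $Pe=\chi P$ with $\chi\in\Omega[\varphi]$, and
also $(P\alpha)e=\chi(P\alpha)$. If the lowest term of $P$ has degree $j$,
then $\chi$ has constant term $\iota(e)^{p^j}$. The same holds for
$P\alpha$, so its lowest term also has degree $j$. If $j>0$, then
$\varphi^{-1}P\in I$, which is impossible. So $P$ is separable. Its roots
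form a finite $\Fp[e]$-module, which is killed by some non-zero
$a\in\Fp[e]$. Hence $a\in\Omega[\varphi]P=I$, and $a\alpha\in R$.
\end{proof}

Choose $e_j\in R_j$ of positive degree. Let $\Psi$ be the diagonal $n\times
n$ matrix with entry $e_j$ on the $j$-th block.

\begin{lemma}\label{rat}
Let $M$ be a matrix over $\Omega[\varphi]$ with $n$ rows, and let $\D'$ be
$\D$ or $\Omega((\varphi))$. The left vector space
\[\{\theta\in\D'^{\,n}\mid\theta\Psi^kM=0\mbox{ for all }k\geq0\}\]
has a basis in reduced echelon form in which every vector is supported on
one block $j$ and has its entries in $E_j$.
\end{lemma}
\begin{proof}
The equations are defined over $\Omega(\varphi)$, and hence so is the unique
reduced echelon basis. Right multiplication by $\Psi$ is an automorphism of
the space. If we replace each basis vector $\nu$ by $e_j^{-1}\nu\Psi$, where
$j$ is the block of its pivot, we again obtain a reduced echelon basis. So
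every entry $\nu_l$ in a block $j'$ satisfies $e_j\nu_l=\nu_le_{j'}$. By
Lemma~\ref{cent}, this gives $\nu_l\in E_j$ if $j'=j$. If $j'\ne j$, it
gives $\nu_l=0$, since otherwise $\nu_lE_{j'}\nu_l^{-1}=E_j$.
\end{proof}

From now on, a {\bf curve} $C$ is a smooth projective irreducible curve
$\overline C$ from which we have removed the poles of given functions
$x_1,\ldots,x_n$, not all constant. A curve in $G$ is replaced by its
normalization. We call $C$ {\bf non-degenerate} if no relation is constant
on it.

Let $P$ be a pole and $z$ a local parameter at $P$. As in [Ku], Section~5,
the polar parts at $P$ form a free $\Omega[\varphi]$-module, with basis
$z^{-j}$, $p\nmid j$. Let $M_P$ be the matrix whose $l$-th row consists of
the coordinates of the polar part of $x_l$. Placing all $M_P$ side by side,
we obtain the {\bf polar matrix} $M$. For $\theta\in\Omega[\varphi]^n$, the
function $\theta(x)$ is constant if and only if $\theta M=0$. We call
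$\theta\in\D^n$ {\bf null} on $C$ if $\theta M=0$.

Let $w$ be a valuation, trivial on $\Omega$, of a field containing the
$x_l$. For $\theta\in\Omega[\varphi]^n$ set
$\pi_w(\theta)=\max\{0,-w(\theta(x))\}$. This is an ultrametric seminorm
with
\begin{equation}\label{pi}
\pi_w(\chi\theta)=\|\chi\|\,\pi_w(\theta)\,,\qquad
\pi_w(\theta)\leq\|\theta\|\max_l\pi_w(x_l)\,.
\end{equation}
By homogeneity and continuity it extends to $\D^n$, and (\ref{pi}) remains
true for $\chi\in\D$. At a pole $P$ we have $\pi_P(\theta)=\max_j
j\,\|(\theta M_P)_j\|$. So $\theta$ is null if and only if all
$\pi_P(\theta)$ vanish. Lemma~\ref{rat} gives:

\begin{corollary}\label{null}
Let $C$ be non-degenerate. If $\theta\in\D^n$ is null on $C$ and
$\theta\Psi\in\D\theta$, then $\theta=0$. In particular, no non-zero vector
in $E_{j,\infty}^{n_j}$ is null on $C$.
\end{corollary}

There is a counterpart at ordinary points.

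\begin{lemma}\label{local}
Let $C$ be non-degenerate and $Q\in C(\Omega)$. Take
$\theta\in\Omega[[\varphi]]^n$ with $\theta\Psi\in\Omega((\varphi))\theta$.
If $\theta(x-x(Q))=0$ in the completed local ring at $Q$, then $\theta=0$.
\end{lemma}
\begin{proof}
The module $U=\Omega[C]/\Omega$ embeds in the free module of polar parts, so
it is free. Represent a basis by functions $b$ vanishing at $Q$, and let
$M^0$ be the matrix expressing the $x_l$ in this basis. By Lemma~\ref{rat}
it suffices to show that $\theta M^0=0$. Otherwise, we have a finite
non-trivial equation $\sum_b\chi_b(b)=0$ with $\chi_b\in\Omega[[\varphi]]$.
Cancelling a power of $\varphi$, we may assume that the constant terms $c_b$
of the $\chi_b$ are not all zero. Differentiation shows that $\sum c_bb$ is
a $p$-th power in $\Omega(C)$, and hence in $\Omega[C]$. So it lies in
$\varphi U$. This is impossible since the $b$ form a basis.
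\end{proof}

\section{Heights and limits of relations}\label{sectlim}
{\bf Proof that Theorem~\ref{ZPG} implies Theorem~\ref{ZP}:} \
On each block, choose an $E_j$-basis consisting of relations, some of which
span all relations that are constant on $C$. By hypothesis, the constant
values of these are $R_j$-linearly independent. Let them generate
$\Gamma_j$. The other basis vectors map $C$, with finite fibres, to a
non-degenerate curve. Suppose that two independent relations vanish at $x$.
After multiplying them by non-zero endomorphisms, we can express them in our
bases. Their components on the other basis vectors take values in the
$\Gamma_j$ at $x$. These components are still independent, because the
constant values are. So Theorem~\ref{ZPG} applies.\QED

We now prepare the proofs of Theorems~\ref{large} and~\ref{small}. As we may
multiply relations by non-zero endomorphisms, we can assume that the
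$\Gamma_j$ are finitely generated. Replacing $\psi_j$ by an isogenous
module, we can assume that $R_j$ is integrally closed ([Go], Section~4.7)
and that $\psi_j$ is monic. Choose a finitely generated field $K_0$ which
contains the $\Gamma_j$, and over which the $R_j$, the curve $\overline C$,
the $x_l$, their poles and local parameters at the poles are defined. The
points in question are algebraic over $K_0$.

Let $y_1,\ldots,y_d$ be a separating transcendence basis of $K_0|\Fp$. Take
new indeterminates $\alpha_l,\beta_l,\vartheta$, and let $k_0$ be the
algebraic closure of $\Fp(\alpha,\beta)$. We embed $\overline K_0$ in the
algebraic closure of $k_0(\vartheta)$ in such a way that
\begin{equation}\label{line}
y_l\;=\;\alpha_l+\beta_l\vartheta\,.
\end{equation}
Then $K:=K_0\,k_0(\vartheta)$ is a finite separable extension of
$k_0(\vartheta)$, and $t\notin k_0$ (see Section~\ref{sectlarge}). For a
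place $v$ of $K|k_0$ we set $|y|_v=\exp(-\ord_vy)$. The {\bf height} $h(y)$
of $y\in\overline K$ is the number of its poles in $K(y)$, divided by
$[K(y):K]$. The height of a point is the sum of the heights of its
coordinates.

A Drinfeld module has a canonical height
$\hh(y)=\lim p^{-rm}h(\psi^m(y))$. It differs from $h$ by a bounded amount,
is subadditive, and satisfies $\hh(a(y))=\|a\|\,\hh(y)$ for $a\in R$ (cf.\
[De2]). So for a tuple $y$, the map $a\mapsto\hh(a(y))$ extends to a
seminorm on vectors $\nu$ over $E_\infty$. We write it as $\hh(\nu\cdot y)$.
It satisfies $\hh(\nu\cdot y)\leq\|\nu\|\sum_l\hh(y_l)$.

Suppose that $Q_1,Q_2,\ldots$ are distinct points as in Theorem~\ref{ZPG},
and let $H_k$ be the height of $x(Q_k)$. Passing to a subsequence, we may
assume that the two relations always belong to the same blocks. We call
their modules $\psi_1,\psi_2$, and we discard all other blocks. There are
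two cases.
\sn
$\bullet$ \ In the {\bf mixed case} the blocks are different. We divide each
relation by an entry of largest norm.
\sn
$\bullet$ \ In the {\bf pure case} there is one block, and $\psi_1=\psi_2$.
We multiply the matrix of the two relations by the inverse of a $2\times2$
submatrix whose determinant has largest norm.
\sn
In both cases we obtain vectors $\lambda_{1,k},\lambda_{2,k}$ of norm $1$,
with entries in $E_1$ and $E_2$ respectively. Some non-zero multiple of
$\lambda_{i,k}$ is a relation whose value at $Q_k$ lies in $\Gamma_i$. After
passing to a subsequence, $\lambda_{i,k}$ converges to a non-zero vector
$\lambda_i$ over $E_{i,\infty}$. In the pure case, $\lambda_1$ and
$\lambda_2$ are linearly independent. Let $\gamma_i$ be a tuple of
generators of $\Gamma_i$. Then there are vectors $\kappa_{i,k}$ over
$E_{i,\infty}$ such that
\begin{equation}\label{lim}
\hh_i\bigl(\lambda_i\cdot x(Q_k)+\kappa_{i,k}\cdot\gamma_i\bigr)
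\;=\;o(1+H_k)\qquad(i=1,2).
\end{equation}
We will derive a contradiction in Section~\ref{sectlarge} if $H_k\to\infty$,
and in Section~\ref{sectsmall} if $H_k$ is bounded.

\section{Two additive series on a product of curves}\label{sectsurf}
Let $C,C'$ be curves with coordinates $x,x'$, and set $X=C\times C'$. A
vector $\Theta=(\theta,\theta')\in\D^{2n}$ is called null on $C$ if $\theta$
is, and null on $C'$ if $\theta'$ is. It is called null on an irreducible
curve $Y\subset X$ if $\pi_w(\Theta)=0$ for all places $w$ of $Y$. We write
$[\Theta]$ for the polynomial part of $\Theta$.

\begin{proposition}\label{surf}
Take $\Theta_1,\Theta_2\in\D^{2n}$ such that
\sn
{\rm(H1)} no non-trivial $\D$-linear combination of them is null on both $C$
and $C'$,
\sn
{\rm(H2)} there is no irreducible curve in $X$ on which both are null.
\sn
Then for every integer $B\geq1$ there are integers $m,\ell\geq1$ and regular
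functions $F_1,\ldots,F_e$ on $X$, with only finitely many common zeros,
which have the following property. Put $d_i=[\varphi^m\Theta_i](x,x')$. Then
each $F_j$ and each $F_jx_l^{B\ell}$ is a root of a monic polynomial
\[Z^b+P_1(d_1,d_2)Z^{b-1}+\ldots+P_b(d_1,d_2)\,,\qquad\deg P_i\leq i\ell\,.\]
If the data are defined over a perfect subfield of $\Omega$, then so may be
the $F_j$ and $P_i$.
\end{proposition}

Let $A$ be the sum of the pole divisors of $(1:x)$ and $(1:x')$ on
$\overline C\times\overline C'$. It is ample, and its support is the
complement of $X$. We use the same letter for its pullbacks, and we write
$w(A)$ for its multiplicity at a divisorial valuation $w$. Further, we set
$\pi_w(\Theta)=\max\{\pi_w(\Theta_1),\pi_w(\Theta_2)\}$. We need {\bf Siu's
inequality} ([La], Theorem~2.2.15, whose proof works in every
characteristic): if $L,L'$ are nef $\mathbb Q$-divisors on a projective
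variety of dimension $d$ and $L^d>d\,L^{d-1}L'$, then $L-L'$ is big.

\begin{lemma}\label{big}
There are a non-zero $F_0\in\Omega[X]$ and $n_1\geq1$ such that
\[w(A)-w(F_0)\;\leq\;n_1\pi_w(\Theta)\]
for all divisorial valuations $w$ of $\Omega(X)|\Omega$.
\end{lemma}
\begin{proof}
Let $V$ be the $\D$-span of $\Theta_1,\Theta_2$. If some non-zero element of
$V$ is null on $C'$, we interchange $C$ and $C'$. By (H2), not all of $V$ is
null on $C$. Choose a pole $P$ of $C$ at which $V$ has non-zero polar parts.
Let $z$ be the local parameter, and let $\delta$ be the largest $j$ such
that the coefficient of $z^{-j}$ is non-zero for some element of $V$. This
coefficient is a linear form on $V$. Choose a basis $\Xi_1,\Xi_2$ of $V$
such that $\Xi_1$ spans its kernel. Then $\Xi_1$ is not null on $C'$. This
is clear if we did not interchange the curves. If we did, then $\Xi_1$ is
null on $C$, and (H1) applies.

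The conditions that the coefficients of $z^{-j}$ vanish for $j\geq\delta$,
or for $j>\delta$, define subspaces of $\D^{2n}$ with bases of polynomial
vectors. So we can approximate $\varphi^m\Xi_1$ and $\varphi^m\Xi_2$, with
error bounded independently of $m$, by polynomial vectors in the first and
in the second subspace respectively. These define functions
\[e_1=f_1+f_1'\,,\qquad e_2=f_2+f_2'\qquad(f_i\in\Omega[C],\ f_i'\in\Omega[C']).\]
Let $\chi\in\Omega[\varphi]$ be the coefficient of $z^{-\delta}$ in $f_2$.
For large $m$, both $\|\chi\|$ and $\deg f_1'$ are at least $cp^m$, where
$c>0$ does not depend on $m$.

We view $F=\Omega(X)$ as a function field in one variable over
$\Omega(e_1)$. We claim that every place $w$ of it above $P$ satisfies
\begin{equation}\label{claim}
w(e_2)\;\leq\;-\|\chi\|\,w(z)\,.
\end{equation}
This is clear if $w$ is trivial on $F'=\Omega(C')$. Assume that it is not.
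Then $F'$ has residue field $\Omega$, whereas the residue of $e_1$ is
transcendental over $\Omega$. So $w$ induces the Gauss valuation on
$F'(e_1)$. Also $\delta\geq2$, since otherwise $f_1$ and $f_1'$ would both
have residues in $\Omega$.

Substituting $\tilde z=z+\eta z^\delta$ for $z$ defines an $F'$-linear ring
homomorphism $\Phi$ from $F'[C]$ to the Tate algebra in $\eta$ over the
completion $F_w$. Setting $\eta=0$ recovers the inclusion. Hence the Gauss
valuation of the Tate algebra induces a valuation $\tilde w$ of $F$ with
$\tilde w\leq w$ on $F'[C]$. Now $\tilde z^{-j}-z^{-j}$ is integral for
$j<\delta$. So $\Phi(e_1)-e_1$ is integral, and the residue of $\Phi(e_1)$
is a polynomial in $\eta$ with transcendental constant term. Therefore,
$\tilde w=w$ on $F'(e_1)$. Every element of $F$ is an element of $F'[C]$
divided by one of $F'[e_1]$. So $\tilde w\leq w$ on $F$, and taking inverses
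we find that $\tilde w=w$. Finally,
\[\tilde z^{-\delta}-z^{-\delta}=-\delta\eta z^{-1}+\mbox{integral terms},
\qquad p\nmid\delta\,.\]
So $\Phi(e_2)-e_2$ has value $-\|\chi\|w(z)$. As $e_2$ is the constant term
of $\Phi(e_2)$, this gives (\ref{claim}).

The sum of $w(z)\deg w$ over all these places is
$[F:\Omega(C)(e_1)]=\deg f_1'$. Counting the poles of $e_2$, we obtain
$[F:\Omega(e_1,e_2)]\geq c^2p^{2m}$. So the pole divisor $D'$ of the map
$(1:e_1:e_2)$, on a model where this map is a morphism, is nef with
$D'^2\geq c^2p^{2m}$. By (\ref{pi}), $D'\cdot A=O(p^m)$ and
\[w(D')\;\leq\;c'\bigl(p^m\pi_w(\Theta)+w(A)\bigr)\,,\]
with $c'$ independent of $m$. By Siu's inequality, $D'-(c'+1)A$ is big for
large $m$, where we take $c'$ to be an integer. A non-zero section $F_0$ of
a multiple of this divisor has the required property.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{surf}:} \
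We must remove the curves on which $F_0$ vanishes. Let $\mathcal Y$ be the
finite set of these curves in $X$. Blow up points outside $X$ until, at
every point where some $Y\in\mathcal Y$ meets the boundary, there are local
coordinates $z,z'$ such that the boundary is $z=0$ and $Y$ is $z'=0$. Each
further blow-up of this point replaces $z'$ by $z'/z$. After finitely many
of them, every $x_l$ and $x_l'$ is a Laurent polynomial in $z$ plus a
regular function. The same is then true for $d_1$ and $d_2$, whatever $m$
is. So $(1:d_1:d_2)$ is a morphism at these points. Resolving its remaining
indeterminacies, we obtain a smooth projective surface $X_m\supset X$ on
which the self-intersections of the curves $Y\in\mathcal Y$ do not depend on
$m$.

Let $D_m$ be the pole divisor of $(1:d_1:d_2)$ on $X_m$. It has no base
points. By (\ref{pi}), $p^m\pi_w(\Theta)\leq w(D_m)+w(A)$. So with
$b=p^m/n_1$, Lemma~\ref{big} shows that
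\[D_m+b\operatorname{div}F_0-(b-1)A\;\geq\;0\,.\]
Take $m$ large. Then $D_m$ is big. Put $\eta=B/(b-1)\leq1/2$, and let $Z$ be
$\eta$ times the effective divisor just displayed. Then
\[L\>:=\>D_m-BA\;\sim_{\mathbb Q}\;(1-\eta)D_m+Z\,.\]
So $L$ is big, and every curve in its stable base locus which meets $X$
belongs to $\mathcal Y$.

Let $L=L_++L_-$ be the Zariski decomposition ([Ba], Chapter~14). The
negative part $L_-$ is the least effective divisor whose subtraction leaves
a nef divisor. So $L_-\leq Z$. For $Y\in\mathcal Y$, the multiplicity of $Y$
in $Z$ is at most $2B\ord_YF_0$. Hence,
\[L_+\cdot Y\;=\;(1-\eta)D_m\cdot Y+(Z-L_-)\cdot Y\;\geq\;
\tfrac12D_m\cdot Y-2B\ord_Y(F_0)\,|Y^2|\,.\]
Summing over the places of $Y$, we have
$D_m\cdot Y\geq p^m\sum_w\pi_w(\Theta)-A\cdot Y$. By (H2) this tends to
infinity with $m$. So $L_+\cdot Y>0$ for large $m$. But the stable base
locus of $L$ lies in the union of the curves orthogonal to $L_+$. Thus for a
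suitable $\ell$, a basis $F_1,\ldots,F_e$ of $H^0(\ell L)$ has only finitely
many common zeros in $X$.

The functions $F_j$ and $F_jx_l^{B\ell}$ lie in $H^0(\ell D_m)$. As the
sections $1,d_1,d_2$ of $D_m$ have no common zero, the section ring of $D_m$
is finite over the graded ring they generate. This gives the monic
equations. Finally, $H^0(\ell L)$ is defined by inequalities for pole orders
which do not depend on the model. So it is stable under all automorphisms of
$\Omega$ that fix the data, and it descends to a perfect field of
definition. The equations then descend by linear algebra.\QED

\section{Points of large height}\label{sectlarge}
This section is devoted to the proof of Theorem~\ref{large}. {\bf We assume
that $H_k\to\infty$.} We write $S$ for a finite set of places of $K|k_0$,
which we may enlarge finitely often, and $\mathcal O$ for the ring of
$S$-integers. We may assume that $\mathcal O$ contains the $\Gamma_i$ and
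the coefficients of all elements of the $R_i$.

\begin{lemma}\label{integral}
We may assume that all $x_l(Q_k)$ are integral over $\mathcal O$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of poles $P$ with
$\pi_P(\lambda_1)=\pi_P(\lambda_2)=0$. Take a pole $P\notin\mathcal P$, say
with $\pi_P(\lambda_i)>0$. For large $m$, a relation $a$ with
$\|a-\psi_i^m\lambda_i\|\leq c_0$ satisfies
$\pi_P(a)>c_0\max_l\pi_P(x_l)$. For large $k$ we also have
$\|a-\psi_i^m\lambda_{i,k}\|\leq c_0$.

Consider an absolute value of $\overline K$ above a place outside $S$. As
$\psi_i$ is monic, the leading coefficients of the elements of $R_i$ are
roots of unity. So $\nu\mapsto\log^+|\nu(x(Q_k))|$ extends to an ultrametric
seminorm on vectors over $E_i$. It is bounded by
$\|\nu\|\max_l\log^+|x_l(Q_k)|$, and it vanishes at $\lambda_{i,k}$. Hence
\[\log^+|a(x(Q_k))|\;\leq\;c_0\max_l\log^+|x_l(Q_k)|\,.\]
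If $S$ is large enough, then at every point reducing to $P$, the functions
$a(x)$ and $x_l$ have the absolute values of their leading terms at $P$. So
$Q_k$ does not reduce to $P$.

Apply Lemma~\ref{rat} to the matrix formed by the $M_P$ with
$P\in\mathcal P$. It shows that each $\lambda_i$ is an
$E_{i,\infty}$-linear combination of relations without poles in
$\mathcal P$. We take a maximal independent family of such relations as our
new coordinates. After enlarging $S$, their values at $Q_k$ are integral for
large $k$. The new curve is non-degenerate. The heights of two non-constant
functions on a curve are comparable, so the new heights also tend to
infinity, and (\ref{lim}) is preserved.
\end{proof}

Enlarging $S$, we may assume that a fixed set of generators of $K[C]$ also
takes integral values at the $Q_k$, and that $\mathcal O$ is \'etale over
$k_0[\vartheta]$. Taylor expansion is the $k_0$-homomorphism
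\[T:K\to K[[s]]\,,\qquad T\vartheta=\vartheta+s\,,\qquad Ty\equiv y\bmod s\,.\]
It maps $\mathcal O$ into $\mathcal O[[s]]$. From now on $\Omega$ is an
algebraic closure of $K((s))$, and we extend $T$ to $\overline K$. A prime
indicates the image under $T$. By (\ref{line}), the $y_l$ and $y_l'$ are
algebraically independent over $\Fp$. So
\begin{equation}\label{disj}
\overline K_0\mbox{ and }\overline K_0'\mbox{ are linearly disjoint over }\Fpb\,.
\end{equation}
In particular $t'\neq t$, which confirms that $t\notin k_0$.

For $v\in S$ and $\rho>0$ we have the Gauss norm
$|\sum f_js^j|_{v,\rho}=\max|f_j|_v\rho^j$ on the series that converge at
radius $\rho$. We extend it to an absolute value of $\Omega$. There is
$\rho_0>0$ such that
\begin{equation}\label{taylor}
|Ty-y|_{v,\rho}\;\leq\;(\rho/\rho_0)\,|y|_v\qquad(y\in K,\ v\in S,\ \rho<\rho_0).
\end{equation}
To see this, let $\varpi\in K$ be a uniformizer at $v$, with Hasse
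derivatives $\partial_j$. Then $Ty=\sum\partial_j(y)(T\varpi-\varpi)^j$ and
$|\partial_jy|_v\leq|\varpi|_v^{-j}|y|_v$. Moreover, $T\varpi$ has a
positive radius of convergence by the implicit function theorem.

Let $\cR\subset\mathcal O[[s]]$ be the ring of series with a positive radius
of convergence at every $v\in S$. Let $\cR^{\rm perf}$ be its perfect hull,
and $\cK$ the fraction field of the latter. As $\rho\to0$, a fixed element
of $\cK$ has absolute value at most $\rho^{-J}$ for some $J$. A fixed
element of $\cR^{\rm perf}$ remains bounded, and if its order in $s$ is
positive, then it is bounded by a positive power of $\rho$.

\begin{lemma}
For $\psi=\psi_i$ there is a series $g=g_i=1+\sum_{j\geq1}g^{(j)}
\varphi^{-j}$ with $g\psi=\psi'g$, whose coefficients $g^{(j)}$ lie in
$\cR^{\rm perf}$ and have positive order in $s$.
\end{lemma}
\begin{proof}
Write $b_0=t$, $g^{(0)}=1$, and $g^{(j)}=0$ for $j<0$. Comparing the
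coefficients of $\varphi^{r-j}$ gives the equation
\[g^{(j)}-(g^{(j)})^{p^r}\;=\;\sum_{l<r}\Bigl(b_l'\,(g^{(j-r+l)})^{p^l}
-b_l^{p^{r-j-l}}g^{(j-r+l)}\Bigr)\,.\]
By induction, and since $b_l'\equiv b_l\bmod s$, the right hand side $y$
lies in $\cR^{\rm perf}$ and has positive order. Take
$g^{(j)}=y+y^{p^r}+y^{p^{2r}}+\ldots\,$.
\end{proof}

On $X=C\times C'$ we consider the vectors
\[\Theta_i\;=\;(g_i\lambda_i\,,\,-\lambda_i')\qquad(i=1,2).\]
They are defined over $\cK$. To verify (H1) and (H2), we use the following
theorem. It applies since $\psi_i$ is a Drinfeld $R_i$-module whose
endomorphism ring is $R_i$. Let $W$ be the group of those automorphisms
$\sigma$ of $\overline K_0|K_0$ which act on $\Fpb$ as an integral power
$\varphi^{n(\sigma)}$.

\begin{theorem}\label{zyw}
{\rm([Zy], Section~1.2 and Theorem~1.1)} \
There are a non-zero $u_i\in\D$ with coefficients in $K_0^{\rm sep}$, and a
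finite-dimensional central division algebra $D_i\subset\D$ over
$E_{i,\infty}$, with the following properties. The ring $u_i^{-1}R_iu_i$
lies in $\Fpb((\varphi^{-1}))$. The map
\[\Pi_i(\sigma)\;=\;\sigma(u_i)\,\varphi^{n(\sigma)}u_i^{-1}\]
is a homomorphism from $W$ onto an open subgroup of finite index in
$D_i^\times$. If $\sigma$ is a Frobenius element at a closed point of a
sufficiently small model of $K_0$, then the reduced characteristic
polynomial of $\Pi_i(\sigma)$ has coefficients in $R_i$.
\end{theorem}

\begin{lemma}
The vectors $\Theta_1,\Theta_2$ satisfy {\rm(H1)} and {\rm(H2)}.
\end{lemma}
\begin{proof}
The series $\delta_i=u_i'^{-1}g_iu_i$ commutes with $u_i^{-1}\psi_iu_i$,
which has positive degree and coefficients in $\Fpb$. Comparing coefficients
recursively, we see that also $\delta_i\in\Fpb((\varphi^{-1}))$.

(H2): Suppose that $\Theta_1$ is null on $Y$. Let $M_Y,M_Y'$ be the polar
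matrices of $x$ and $x'$ on $Y$. Then $g_1\lambda_1M_Y=\lambda_1'M_Y'$. If
both sides vanish, then by Lemma~\ref{rat}, a relation in $x$ and a relation
in $x'$ are constant on $Y$. By non-degeneracy, both projections of $Y$ are
then constant, which is absurd. So $g_1$ is a quotient of entries of
$\lambda_1'M_Y'$ and $\lambda_1M_Y$. Hence the coefficients of
$u_1=g_1^{-1}u_1'\delta_1$ lie in the perfect hull of a finitely generated
extension of $K_0\overline K_0'$. They are separable over $K_0$, so by
(\ref{disj}) they lie in a finite extension of $K_0\Fpb$. Therefore, $\Pi_1$
takes only finitely many values on the elements with $n(\sigma)=0$. As
$\|\Pi_1(\sigma)\|=p^{n(\sigma)}$, this contradicts the openness of its
image.

(H1): Suppose that $\nu_1\Theta_1+\nu_2\Theta_2$ is null on both factors,
with $(\nu_1,\nu_2)\ne0$. By Corollary~\ref{null}, $\lambda_iM\ne0$, so both
$\nu_i$ are non-zero. On $C$ we find that
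\[\lambda_2M=\chi\lambda_1M\,,\qquad\chi=-g_2^{-1}\nu_2^{-1}\nu_1g_1\,.\]
The first equation shows that $\chi$ has coefficients in the perfect hull of
$K_0$. On $C'$ we find that $\chi'=-\nu_2^{-1}\nu_1$. Hence
$g_2\chi=\chi'g_1$, that is,
\[u_2^{-1}\chi u_1\;=\;\delta_2^{-1}u_2'^{-1}\chi'u_1'\delta_1\,.\]
By (\ref{disj}), this series has coefficients in $\Fpb$. So $\sigma\in W$
acts on it as conjugation by $\varphi^{n(\sigma)}$. Since $\sigma$ fixes
$\chi$, this means that $\chi\Pi_1(\sigma)=\Pi_2(\sigma)\chi$.

The image of $\Pi_i$ generates $D_i$ as a ring, because it is open and
contains elements of norm $>1$. So conjugation by $\chi$ is an isomorphism
$D_1\to D_2$, and it respects reduced norms. Let $e_i$ be the reduced norm
of $\Pi_i(\sigma)$, for a Frobenius element $\sigma$ as in
Theorem~\ref{zyw}. Then $e_i\in R_i$ has positive degree and $\chi
e_1=e_2\chi$. In the pure case, $e_1=e_2$. With the corresponding matrix
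$\Psi$, the null vector $\theta=\lambda_2-\chi\lambda_1$ satisfies
$\theta\Psi=e_2\theta$. By Corollary~\ref{null}, $\lambda_2=\chi\lambda_1$.
In the mixed case this is impossible since the blocks are different. In the
pure case it implies that $\chi\in E_{1,\infty}$, contrary to the
independence of $\lambda_1$ and $\lambda_2$.
\end{proof}

Let $L=K(Q_k)$ and $d=[L:K]$. Let $Q^{(1)},\ldots,Q^{(d)}\in C(\Omega)$ be
the images of $Q_k$ under the $K$-embeddings of $L$, repeated according to
the inseparable degree. Let $Q'^{(1)},\ldots,Q'^{(d)}\in C'(\Omega)$ be its
images under the embeddings that extend $T|_K$, repeated in the same way.
For $\varepsilon>0$ put $\rho=\exp(-\varepsilon H_k)$. For a function $F$ on
$X(\Omega)$ we set
\[\size(F)\;=\;\sum_{v\in S}\,\frac1{d^2}\sum_{i,j}
\log^+|F(Q^{(i)},Q'^{(j)})|_{v,\rho}\,.\]
By (\ref{taylor}), $T$ is an isometry. So if $F\in K[C]$ has an integral
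value at $Q_k$, then $\size(F)=\size(F')=h(F(Q_k))$. For a vector $\Theta$
of Laurent polynomials in $\varphi$ over $\cK$, define
\[N(\Theta)\;=\;\limsup_{\varepsilon\to0}\;\limsup_{k\to\infty}\;
\size(\Theta(x,x'))/H_k\,.\]
This function is subadditive, it is unchanged by scalars in $\cK^\times$,
and $N(\varphi\Theta)=pN(\Theta)$. Summing geometric series gives
\begin{equation}\label{N}
N(\Theta)\leq4n\|\Theta\|\,,\qquad N(\chi\Theta)\leq2\|\chi\|N(\Theta)\,.
\end{equation}
So $N$ extends by continuity to vectors over $\cK((\varphi^{-1}))$, and
(\ref{N}) remains valid.

\begin{lemma}\label{Nzero}
We have $N(\Theta_1)=N(\Theta_2)=0$.
\end{lemma}
\begin{proof}
We drop the index $i$. Fix $m$, and choose a relation $a$ with
$\|a-\psi^m\lambda\|\leq c_0$. Since $\psi'^mg=g\psi^m$, the vector
$\psi'^m\Theta$ differs from $(ga,-a')$ by a vector of norm at most $c_0$.
By (\ref{N}), it suffices to bound $N(ga,-a')$ independently of $m$.

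Multiply (\ref{lim}) by $\psi^m$ and approximate the coefficients by
elements of $R$. We obtain $\gamma=\gamma(k)\in\Gamma$ such that the
function $y=a(x)-\gamma$ satisfies $h(y(Q_k))\leq(c_0+o(1))H_k$. In
particular, $h(\gamma)\leq c_mH_k$ for large $k$, with $c_m$ depending on
$m$. Let $\tilde g$ be the truncation of $g$ after the term $\varphi^{-b}$.
Then
\[\tilde g(a(x))-a'(x')\;=\;\tilde g(y)-y'+\bigl(\tilde g(\gamma)-\gamma'\bigr)\,.\]
The first two terms have total size at most $(3c_0+o(1))H_k$.

For the last term, fix $\varepsilon$ and a large $j$. As $\Gamma/\psi^j
\Gamma$ is finite, we can write $\gamma=\psi^j(\delta)+\gamma_0$ with
$\delta\in\Gamma$ and with $\gamma_0$ in a fixed finite set. Then
$h(\delta)\leq p^{-rj}c_mH_k+O(1)$, and
\[\tilde g(\gamma)-\gamma'=(\tilde g\psi^j-\psi'^j\tilde g)(\delta)
+\psi'^j\bigl(\tilde g(\delta)-\delta'\bigr)+\tilde g(\gamma_0)-\gamma_0'\,.\]
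The operator $\tilde g\psi^j-\psi'^j\tilde g$ has coefficients in
$\cR^{\rm perf}$, and its degree is less than $rj-b$. So the first summand
has size at most $p^{-b}c_mH_k+O(1)$. The coefficients of $\tilde g-1$ are
bounded by a positive power of $\rho$, and $\log|\delta|_v\leq h(\delta)$.
Hence if $j$ is large in terms of $\varepsilon$, $b$ and $m$, then
$|\tilde g(\delta)-\delta|_{v,\rho}\leq1$ for large $k$. By (\ref{taylor}),
also $|\delta'-\delta|_{v,\rho}\leq1$. So the remaining summands have size
$O(1)$. We have shown that $N(\tilde ga,-a')\leq3c_0+p^{-b}c_m$. Now let $b$
tend to infinity.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{large}:} \
Apply Proposition~\ref{surf} over $\cK$, with $B>8n^2$. By Lemma~\ref{Nzero}
and (\ref{N}), $N([\varphi^m\Theta_i])\leq4n$. Raising the $F_l$ to a power
of $p$ and multiplying them by a constant, we may assume that they are
polynomials over $\cR$ in our generators of $K[C]$ and their images under
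$T$. This only changes $\ell$ and the $P_i$. At every point of $X(\Omega)$,
the monic equations give
\begin{equation}\label{point}
\log\max_l|F_l|+B\ell\max_l\log^+|x_l|\;\leq\;
\ell\,(\log^+|d_1|+\log^+|d_2|)+J_1\varepsilon H_k\,.
\end{equation}
Here $|\cdot|=|\cdot|_{v,\rho}$ and $k$ is large. The constant $J_1$, like
$J_2$ below, depends neither on $k$ nor on $\varepsilon$.

We need a lower bound for the first term. With indeterminates $Z_l$,
consider
\[\mathcal N(Z)\;=\;\prod_{i,j}\,\sum_lZ_l\,F_l(Q^{(i)},Q'^{(j)})\,.\]
Let $\mathcal O_L$ be the integral closure of $\mathcal O$ in $L$. Then
$\mathcal N$ is a norm from the finite projective $\cR$-algebra
$\mathcal O_L\otimes_{\mathcal O}\cR\otimes_{\mathcal O}\mathcal O_L$, where
the second tensor product is formed by means of $T$. So its coefficients lie
in $\cR$. For large $k$ they converge at radius $\rho$, since the
coefficients of the $F_l$ and all elements of $T(\mathcal O)$ do.

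The $F_l$ have finitely many common zeros. So the ideal they generate in
$\cK[X]$ contains a non-zero polynomial in the non-constant function $x_1$.
Scale it so that its reduction modulo $s$ is defined and non-zero. Extend
$\ord_s$ to $\Omega$. It is trivial on $\overline K$ and on $\overline K'$.
For all but finitely many $k$, no $x_1(Q^{(i)})$ reduces to a root of the
reduced polynomial. It follows that
$\min_l\ord_sF_l(Q^{(i)},Q'^{(j)})\leq J_2$. By the Gauss lemma, some
coefficient of $\mathcal N$ has order at most $J_2d^2$. Its first non-zero
Taylor coefficient $f$ lies in $\mathcal O$, so
$\sum_{v\in S}\log|f|_v\geq0$. Applying the Gauss lemma to each
$|\cdot|_{v,\rho}$, we obtain
\[\sum_{v\in S}\frac1{d^2}\sum_{i,j}\log\max_l
|F_l(Q^{(i)},Q'^{(j)})|_{v,\rho}\;\geq\;-|S|\,J_2\,\varepsilon H_k\,.\]

Now we average (\ref{point}) over $i,j$ and sum over $S$. The second term on
the left contributes at least $B\ell H_k/n$. Divide by $\ell H_k$, and let
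first $k\to\infty$ and then $\varepsilon\to0$. The result is $B/n\leq8n$, a
contradiction.\QED

\section{Points of bounded height}\label{sectsmall}
This section is devoted to the proof of Theorem~\ref{small}. {\bf We assume
that $H_k$ is bounded.} By (\ref{lim}), $\hh_i(\kappa_{i,k}\cdot\gamma_i)$
is bounded. Modulo the kernel of this seminorm, the $\kappa_{i,k}$ thus lie
in a compact set, and we may assume that they converge to some $\kappa_i$.
Append $\gamma_i$ to the block of $\psi_i$ as constant coordinates. We write
$\xi$ for the resulting tuple, and $\mu_i$ for $(\lambda_i,\kappa_i)$. Then
\begin{equation}\label{zero}
\hh_i(\mu_i\cdot\xi(Q_k))\;\longrightarrow\;0\,.
\end{equation}
Let $r_i$ be the degree of $\psi_i$. For $N\geq1$ put $N_1=r_2N$,
$N_2=r_1N$ and $\Delta=p^{r_1r_2N}$. Choose vectors $a_i$ over $R_i$ with
$\|a_i-\psi_i^{N_i}\mu_i\|\leq c_0$. Then (\ref{zero}) gives
\begin{equation}\label{bdd}
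h\bigl(a_i(\xi(Q_k))\bigr)=O(1)\qquad\mbox{for }k\geq k(N)\,.
\end{equation}
Here and below, implied constants do not depend on $N$.

Fix a pole $v$ of $t$ in $K$. We recall the analytic theory ([Go],
Chapter~4), which holds over every complete algebraically closed extension
$\MM$ of $(K,|\cdot|_v)$. The module $\psi_i$ has an entire, additive and
surjective exponential $\exp_i$. It satisfies $a\circ\exp_i=\exp_i\circ\,
\iota(a)$ for $a\in R_i$, and it has a local inverse
$\log_i\in\MM[[\varphi]]$. Its kernel $\Lambda_i$ is a lattice of rank $r_i$
over $\Fp[t]$. Let $\cL_i$ be the span of $\Lambda_i$ over $\Fp((1/t))$.
This space is locally compact, and $\Lambda_i$ is cocompact in it. The map
$\iota$ extends to a continuous embedding of $E_{i,\infty}$ in $\MM$, whose
image stabilizes $\cL_i$. We use two consequences of the Weierstrass
preparation theorem.
\sn
$\bullet$ \ The preimage of a bounded set under $\exp_i$ lies within bounded
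distance of $\Lambda_i$.
\sn
$\bullet$ \ An analytic map between open subsets of $\MM^m$ is open at every
point that is isolated in its fibre (cf.\ [Ab]).
\sn
We apply $\exp$ and $\log$ to tuples block by block.

\begin{lemma}
For a suitable $\MM$, there are $Q\in C(\MM)$ and a tuple $u^*$ with
$\exp u^*=\xi(Q)$ and $\iota(\mu_i)\cdot u^*\in\cL_i$ for $i=1,2$.
\end{lemma}
\begin{proof}
Work first over the completed algebraic closure of $K_v$. By (\ref{bdd}),
for every $N$ there is a conjugate of some $Q_k$ at which $\xi$, $a_1(\xi)$
and $a_2(\xi)$ all have absolute value $O(1)$. Choose a bounded preimage
$u_N$ of the value of $\xi$ under $\exp$. Then $\iota(a_i)\cdot u_N$ has
distance $O(1)$ from $\Lambda_i$. So $\iota(\mu_i)\cdot u_N$ has distance
$O(|t|^{-N})$ from $\cL_i$. Let $\MM$ be a metric ultrapower of our field,
that is, the field of bounded sequences modulo those tending to $0$ along a
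non-principal ultrafilter. Our sequences define $Q$ and $u^*$ over $\MM$. As
$\cL_i$ is locally compact, $\iota(\mu_i)\cdot u^*\in\cL_i$.
\end{proof}

We enlarge $\MM$ so that its residue field has infinite transcendence degree
over $k_0$. Let $\zeta$ be a local parameter at $Q$. On a small disc, put
\[u(\zeta)=u^*+\log(\xi(\zeta)-\xi(Q))\,,\qquad
y_i(\zeta)=\iota(\mu_i)\cdot u(\zeta)\,,\qquad\bar y_i=y_i-y_i(0)\,.\]
We have $\bar y_i=\theta_i(x-x(Q))$, where
$\theta_i=\iota(\lambda_i)\log_i$ satisfies $\theta_i\psi_i=t\theta_i$. By
Lemma~\ref{local}, $\bar y_i\ne0$. In the pure case, the same lemma shows
that $\bar y_1,\bar y_2$ are linearly independent over $\MM$.

A {\bf form of type $i$} in the variables $\zeta_1,\ldots,\zeta_m$ is an
$\Fp[t]$-linear combination of $y_i(\zeta_1),\ldots,y_i(\zeta_m)$. We say
that it is {\bf real} at a point if its value there lies in $\cL_i$. A {\bf
witness} consists of $m$ forms $\Phi_1,\ldots,\Phi_m$ in $m$ variables and a
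point $\zeta^*$ of the polydisc such that
\sn
$\bullet$ \ $\zeta^*$ is isolated in its fibre under $(\Phi_1,\ldots,\Phi_m)$,
\sn
$\bullet$ \ $\Phi_1,\ldots,\Phi_m$ are real at $\zeta^*$,
\sn
$\bullet$ \ some form $\Phi_0=y_i(\zeta_j)$ is not real at $\zeta^*$.

\begin{lemma}\label{comm}
If there is no witness, then $\bar y_2=c\,\bar y_1^{\,p^j}$ for some
$c\in\MM^\times$ and $j\in\mathbb Z$.
\end{lemma}
\begin{proof}
As there is no witness with $m=1$, the functions $y_1$ and $y_2$ are real at
the same points. These points accumulate at $0$. Write
$\bar y_i=z_i^{q_i}$, where $q_i$ is a power of $p$ and the derivative of
$z_i$ is not identically zero. We move the origin to a real point where
neither derivative vanishes. By additivity and the identity theorem, this
does not affect the assertion. Now $z_1$ and $z_2$ are local parameters, so
$z_2=F(z_1)$ for an invertible convergent power series $F$. We have to show
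that $F$ is linear.

Put $\alpha=t^{1/q_1}$, $\beta=t^{1/q_2}$ and $G(z)=F^{-1}(\beta F(z))$.
Consider the commutator
\[S(z)\;=\;G(\alpha z)-\alpha G(z)\,.\]
If $S=0$, then $G$ is linear because $\alpha$ is not a root of unity. So
$G(z)=\beta z$ and $F(\beta z)=\beta F(z)$, whence $F$ is linear.

Suppose that $S\ne0$. Its order $e$ is at least $2$. On a small disc we have
$|S(z)|=b|z|^e$ for a constant $b$, and $S$ takes all sufficiently small
values. Let $\cL=\cL_1^{1/q_1}$. The absolute values of the non-zero
elements of $\cL$ form finitely many cosets of $|\alpha|^{\mathbb Z}$, say
$n_0$ of them. So $n_0J+O(1)$ of these values lie between $|\alpha|^{-J}$
and $1$. Only $n_0J/e+O(1)$ numbers in this range have the form $b|z|^e$
with $z\in\cL$. Hence there are arbitrarily small $z\notin\cL$ with
$S(z)\in\cL$.

Now take the four forms
\[y_1(\zeta_2)-ty_1(\zeta_1)\,,\quad y_2(\zeta_3)-ty_2(\zeta_2)\,,\quad
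y_2(\zeta_4)-ty_2(\zeta_1)\,,\quad y_1(\zeta_3)-ty_1(\zeta_4)\,.\]
They are real at the origin. Near the origin, the set where the first three
take the same values as at the origin is parametrized by $z=z_1(\zeta_1)$:
\[z_1(\zeta_2)=\alpha z\,,\qquad z_1(\zeta_3)=G(\alpha z)\,,\qquad
z_1(\zeta_4)=G(z)\,.\]
On this set, the fourth form differs from its value at the origin by
$S(z)^{q_1}$, which is not constant. So a small $z\notin\cL$ with
$S(z)\in\cL$ gives a witness, with $\Phi_0=y_1(\zeta_1)$. This contradicts
our assumption.
\end{proof}

\begin{corollary}
There is a witness, possibly after replacing $\mu_2$ by $\mu_1+\mu_2$ in the
pure case.
\end{corollary}
\begin{proof}
Suppose that $\bar y_2=c\,\bar y_1^{\,p^j}$. In the mixed case we may assume
by symmetry that $j\geq0$. The non-zero vector
$\theta=\theta_2-c\varphi^j\theta_1$ annihilates $x-x(Q)$. With
$e_1=\psi_1$ and $e_2=\psi_2^{p^j}$ it satisfies
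$\theta\Psi=t^{p^j}\theta$. This contradicts Lemma~\ref{local}. In the pure
case, $j\ne0$ by linear independence. Then
$\bar y_1+\bar y_2=\bar y_1+c\,\bar y_1^{\,p^j}$ is not a monomial in
$\bar y_1$. So Lemma~\ref{comm} gives a witness for $\mu_1$ and
$\mu_1+\mu_2$. This pair also satisfies (\ref{zero}).
\end{proof}

\noindent{\bf Proof of Theorem~\ref{small}:} \
Fix a witness. In the form $\Phi_l$ of type $i$, replace $t$ by $\psi_i$,
and replace $y_i(\zeta_j)$ by the function $a_i(\xi)$ on the $j$-th factor
of $C^m$. This gives $f_0,\ldots,f_m\in K[C^m]$. On the polydisc,
\[f_l\;=\;\exp_i\bigl(t^{N_i}\Phi_l^{(N)}\bigr)\,,\]
where $\Phi_l^{(N)}$ arises from $\Phi_l$ when $\iota(\mu_i)$ is replaced by
$t^{-N_i}\iota(a_i)$. The latter vector tends to $\iota(\mu_i)$. We claim
that there is $c>0$ such that for large $N$,
\begin{equation}\label{deg}
[K(C^m):k_0(f_0,\ldots,f_m)]\;\geq\;c\,\Delta^{m+1}\,.
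\end{equation}

Choose a neighbourhood $U$ of $\zeta^*$ on which, for all large $N$, the
distance of $\Phi_0^{(N)}$ from its space $\cL_i$ is bounded below by a
fixed positive number. Multiplication by a fixed power of $t$ then moves its
values so far from $\Lambda_i$ that their exponentials $y$ satisfy
$\log|y|\geq1$ and $|\psi_i(y)|=|y|^{p^{r_i}}$. Hence
$\log|f_0|\gg\Delta$ on $U$.

Next, regard the perturbations of $\iota(\mu_1)$ and $\iota(\mu_2)$ as
additional variables, and append them to the map $(\Phi_1,\ldots,\Phi_m)$ as
additional components. The point $(\zeta^*,0)$ is isolated in its fibre, so
this map is open there. Hence there is a fixed ball around
$(\Phi_l(\zeta^*))_{l\geq1}$ which lies in the image of $U$ under
$(\Phi_l^{(N)})_{l\geq1}$ for all large $N$.

Choose $w_1,\ldots,w_m\in\MM$ such that the elements $\tau_l=\exp_i(w_l)$
are units with algebraically independent residues over $k_0$. Here $i$ is
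the type of $\Phi_l$. The centre of our ball is real. So the ball contains
$\gg\Delta^m$ points of the form $(t^{-N_i}(w_l+\omega_l))_l$ with
$\omega_l\in\Lambda_i$. This gives $\gg\Delta^m$ distinct points of $U$ at
which $f_l=\tau_l$ for $1\leq l\leq m$. Each of them is a generic point of
$C^m$ over $K$. It therefore defines an embedding of $K(C^m)$ in $\MM$ which
induces the Gauss extension of $v$ on $K(f_1,\ldots,f_m)$. View $K(C^m)$ as
a function field in one variable over $k_0(f_1,\ldots,f_m)$. The number of
poles of $f_0$ above $v$ is at least the sum of $\log^+|f_0|$ over these
embeddings. This proves (\ref{deg}).

Take a normal projective model of $K(C^m)|k_0$ which maps to the curve with
function field $K$, and on which $f_0,\ldots,f_m$ define morphisms to
$\mathbb P^1$. Let $L$ be the sum of their pole divisors, and $L'$ the pole
divisor of $t$. Both are nef. By (\ref{deg}), $L^{m+1}\gg\Delta^{m+1}$. The
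$f_l$ have degree $O(\Delta)$ in the coordinates of $C^m$, so
$L^mL'=O(\Delta^m)$ by B\'ezout's theorem. By Siu's inequality,
$L-c'\Delta L'$ is big for some rational $c'>0$ independent of $N$. A point
of $C^m(\overline K)$ defines a curve in our model. Intersecting this curve
with an effective divisor equivalent to a multiple of $L-c'\Delta L'$, we
obtain
\[h(f_0)+\ldots+h(f_m)\;\geq\;c'\Delta\,h(t)\]
at all points of $C^m(\overline K)$ outside a proper closed subset.

The points $(Q_{k_1},\ldots,Q_{k_m})$ with all $k_j\geq k(N)$ are Zariski
dense in $C^m$. By (\ref{bdd}), the left hand side is $O(1)$ at these
points. As $h(t)>0$, this is a contradiction for large $N$.\QED

Theorems~\ref{large} and~\ref{small} together prove Theorem~\ref{ZPG}, and
hence also Theorem~\ref{ZP}.

\end{document}
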